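# The Symmetry Conjecture for small stretch factors is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farb, Leininger and Margalit conjectured that a pseudo-Anosov map of a closed genus g surface with g log λ bounded is a finite order map composed with a map supported on a subsurface of bounded size. We give counterexamples in which the support must have size linear in g. If the finite order map is replaced by a rotation of a subsurface, we show that size g^{2/5} can still be necessary, and that size O(g^{1−δ}) always suffices.

## 1. Introduction

Let S_g be the closed oriented surface of genus g ≥ 2. Let Ψ(L) be the set of pseudo-Anosov classes φ ∈ Mod(S_g), over all g, whose stretch factor satisfies g log λ(φ) ≤ L. Penner [Pe] showed that for large L this set has members in every genus. His examples are rotations composed with three Dehn twists. Farb, Leininger and Margalit conjectured that this is the general picture.

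**Symmetry Conjecture** [Ma, Conjecture 10.14]. *Every φ ∈ Ψ(L) is the product of a finite order element and a reducible element whose support has |χ| bounded independently of g.*

**Previous results.** The main structure theorem for Ψ(L) is due to Farb, Leininger and Margalit [FLM], with another proof by Agol [Ag]. It says that, after removing singularities, the elements of Ψ(L) have only finitely many mapping tori. Conversely, fibered faces produce infinite families in Ψ(L) (McMullen [Mc]). Hironaka's quotient families [Hi] give whole segments of fibered faces whose monodromies have the conjectured form. Dehornoy [De] found families of Lorenz knots whose monodromies act like periodic maps outside a part of bounded size. To my knowledge, no unbounded lower bound and no general sublinear upper bound for the support was known.

**Results.** For φ, ρ ∈ Mod(S_g) put

d(φ,ρ) = rank(φ_* − ρ_*) on H₁(S_g; ℂ).

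If φ = ρη or φ = ηρ with η supported on a subsurface Y, then d(φ,ρ) ≤ b₁(Y). If instead η is a product of s Dehn twists, then d(φ,ρ) ≤ s.

**Theorem A.** *There are L, c > 0 and, for all large g in an arithmetic progression, classes φ_g ∈ Ψ(L) ∩ Mod(S_g) such that d(φ_g,ρ) ≥ cg for every finite order ρ ∈ Mod(S_g).*

If the support Y has no disc components and a annular components, Theorem A gives 2|χ(Y)| + a ≥ cg. So the conjecture fails, and by the largest possible order of magnitude. Here we read the conjecture as bounding the size of the support, so that a is bounded too, as is automatic for connected Y. We do not treat multitwists on arbitrarily many curves as small.

Theorem A ends with a congruence on the genus, so one might try to repair the conjecture by allowing more general ρ. A *subsurface rotation* is a map that has finite order on a connected subsurface and is the identity outside a collar neighbourhood of it.

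More generally, suppose ρ preserves a possibly empty multicurve. Cutting along it and capping with discs gives a closed surface R and a mapping class ρ_R. Call ρ *k-periodic* if, for some such multicurve, ρ_R has a finite order representative that is the identity outside at most k orbits of components. Finite order elements and subsurface rotations are 1-periodic. A product of k subsurface rotations with disjoint supports is k-periodic.

**Theorem B.**

1. *There are L, c > 0 and, for infinitely many g, classes φ_g ∈ Ψ(L) ∩ Mod(S_g) with d(φ_g,ρ) ≥ c g^{2/5} for every 1-periodic ρ.*
2. *For every k there are L and, for infinitely many g, classes φ_g ∈ Ψ(L) ∩ Mod(S_g) such that the minimum of d(φ_g,ρ) over k-periodic ρ tends to infinity.*

A weaker form of the conjecture is true.

**Theorem C.** *For every L there are C, δ > 0 such that every φ ∈ Ψ(L) ∩ Mod(S_g) equals ρη, where ρ is a subsurface rotation and η is supported on a subsurface Y with b₁(Y) ≤ C g^{1−δ}.*

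Thus, for large L, the worst-case support relative to subsurface rotations lies between orders g^{2/5} and g^{1−δ}. I do not determine the exact exponent, or whether bounded support suffices when k may depend on L.

**Method.** The guiding idea comes from the work of Cantwell, Conlon and Fenley on endperiodic maps [CCF, §§2.1 and 12]. An end of such a map spirals onto a compact surface F. There the map is the deck translation of an infinite cyclic cover of F, recorded by a weighted *juncture*. Monodromies of different foliations are compared by transferring along a common transverse flow.

A large fiber close to a fixed fiber F contains a long finite piece of such a spiral. Closing up the spiral proves Theorem C. For Theorems A and B we show that the weights of the juncture on ∂F survive small perturbations of the monodromy, because signatures detect them. A nearby periodic map needs a branch point for each weight, and Riemann–Hurwitz leaves almost no room for others.

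## 2. Signature invariants

Let R be a closed oriented surface, possibly disconnected. Give H₁(R;ℂ) the nondegenerate Hermitian form ⟨x,y⟩ = ±i x·ȳ. For an isometry A and s ∈ ℝ define

q_{A,s}(x) = Re(e^{−is}⟨Ax,x⟩),  τ(A) = ¼ ∫₀^{2π} sig(q_{A,s}) sin s ds,

where sig is the signature. This is a Fourier coefficient of a variant of the classical signature function of a monodromy; compare [Ne]. For a prime p put

J_p(A) = π(τ(A^p) − τ(A)/p).

Let μ(A) be the largest dimension of an eigenspace of A. We apply τ, J_p and μ to mapping classes through their action on homology. The invariants τ and J_p are additive over orthogonal sums and vanish on the identity. Also |τ| ≤ dim H₁(R;ℂ).

**Lemma 1.**

(a) *If r = rank(A − B), then |J_p(A) − J_p(B)| ≤ 2π(p+1)r and μ(B) ≤ μ(A) + r.*

(b) *If ρ_R is obtained from ρ by cutting and capping, then J_p(ρ_R) = J_p(ρ) and μ(ρ_R) ≤ μ(ρ).*

*Proof.* (a) The forms q_{A,s} and q_{B,s} agree on ker(A − B). Restricting to a subspace of codimension r changes a signature by at most r. Hence |τ(A) − τ(B)| ≤ 2r. Now use rank(A^p − B^p) ≤ pr. The bound on μ is immediate.

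(b) Let A be a power of ρ_*, and let I be the span of the cutting curves. Then I is invariant and isotropic, and I^⊥/I = H₁(R;ℂ). The Hermitian form of q_{A,s} is ⟨Qx,y⟩, where Q = (e^{−is}A + e^{is}A^{−1})/2.

For all but finitely many s ∈ [0,2π], Q is invertible and QI = I. Then q_{A,s} is nondegenerate, and I is isotropic for it, with orthogonal complement I^⊥. Its signature therefore equals that of the induced form on I^⊥/I.

Finally, μ(A) is the least number of generators of the ℂ[t]-module defined by A. Over a principal ideal domain this number does not increase on passing to submodules or quotients. ∎

Suppose ρ has finite order. Choose an orthogonal eigenbasis with ⟨e_j,e_j⟩ = ε_j = ±1 and eigenvalues e^{it_j}. Since ∫₀^{2π} sign(cos(s − t)) sin s ds = 4 sin t, we get τ(ρ) = Σ ε_j sin t_j. This is the imaginary part of the equivariant signature.

If the fixed points x of ρ are isolated, with rotation angles 2πθ_x, the G-signature theorem [AS, §6] therefore gives

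τ(ρ) = Σ_x cot(πθ_x).  (1)

We fix the sign of ⟨ , ⟩ so that (1) holds as written.

When ρ^p also has isolated fixed points, a fixed point of ρ with angle 2πθ contributes to J_p the quantity

u_p(θ) = π cot(πpθ) − (π/p) cot(πθ).

The poles at θ = 0 cancel. The only poles of u_p on ℝ/ℤ are the points j/p with p ∤ j, and near them

u_p(θ) = 1/(pθ − j) + O(1).  (2)

Different primes have disjoint sets of poles. This is the point of the definition of J_p.

**Lemma 2.** *Fix a finite set 𝒫 of primes. Let ρ be an orientation-preserving diffeomorphism of R of order ν that is transitive on components. Call an orbit singular if it has fewer than ν points, and let κ be the number of singular orbits. Then κ ≤ 2μ(ρ) + 4.*

*There are pairwise disjoint sets O_p (p ∈ 𝒫) of singular orbits, each o ∈ O_p having 1 or p points, and nonzero integers b_o, such that*

J_p(ρ) = ν s_p + O(κ),  where s_p = Σ_{o∈O_p} 1/b_o.  (3)

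*Put m_p = |O_p| and e = κ − Σ m_p, and let g₀ be the genus of R/ρ. Then*

−χ(R) ≥ ν(2g₀ − 2 + Σ_p m_p + e/2) − O(κ).  (4)

*The implied constants depend only on 𝒫.*

*Proof.* The Riemann–Hurwitz formula is

−χ(R) = ν(2g₀ − 2) + Σ_{o singular} (ν − |o|).  (5)

Each term of the sum is at least ν/2. There are at most ν eigenvalues, so

νμ(ρ) ≥ dim H₁(R;ℂ) ≥ −χ(R) ≥ ν(κ/2 − 2).

This bounds κ. Once the sets O_p are constructed, (4) also follows from (5).

By transitivity, each power of ρ is either the identity or has isolated fixed points. If ν ≤ max 𝒫, then (1) gives J_p(ρ) = O(κ), and we take every O_p empty.

Suppose ν > max 𝒫. The fixed set of ρ^p consists of the orbits of sizes 1 and p. Put every orbit of size p into O_p. At its points ρ^p rotates by 2πpb/ν for an integer b with 0 < |b| ≤ ν/(2p). The orbit contributes πp cot(πpb/ν) = ν/b + O(1) to J_p, and nothing for the other primes.

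Fix disjoint neighbourhoods of all the poles of all the u_p. Put a fixed point into O_p if its rotation number θ lies in the neighbourhood of a pole j/p. By (2) it contributes ν/b + O(1) to J_p, where b = ν(pθ − j). This is an integer, and it is nonzero because θ has order ν > p in ℝ/ℤ. Every fixed point outside O_p contributes O(1) to J_p. Summing proves (3). ∎

## 3. Constructing examples

We use three standard facts about compact oriented 3-manifolds fibered over the circle.

**(F1)** Fix a flow transverse to the fibers and tangent to the boundary. An integral class represented by a closed 1-form positive on the flow is the class of a fibration. Its monodromy is the first return map, and up to conjugacy it depends only on the class. The fiber is connected exactly when the class is primitive [Th1].

**(F2)** A fibration with pseudo-Anosov monodromy lies in the cone over an open face of the Thurston norm ball. Every class in this cone is represented by a closed 1-form that is nonsingular, also on the boundary. Every primitive integral class α in the cone has pseudo-Anosov monodromy and a fiber of Euler characteristic −‖α‖. The function ‖α‖ log λ(α) extends continuously to the open face and tends to infinity at its boundary [Th1, Fr].

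**(F3)** For a fiber of negative Euler characteristic, the monodromy is pseudo-Anosov exactly when the mapping torus is hyperbolic [Th3]. After excluding finitely many slopes on each cusp, all Dehn fillings of a finite volume hyperbolic manifold are hyperbolic [Th2].

The *capped monodromy* is obtained by filling all boundary circles of the fiber with discs.

Our building block is a spiral closed up after n turns. Let D be a compact connected planar surface and ξ ∈ H¹(D;ℤ). The *weights* of ξ are its values on the oriented boundary circles. They count, with signs, the endpoints of a juncture dual to ξ.

**Lemma 3.** *Let n be large and coprime to every nonzero weight. The fiber of ξ + n[dt] on D × S¹ is an n-fold cyclic cover of D. Each boundary circle of nonzero weight has connected preimage. The capped monodromy ρ satisfies J_p(ρ) = O(1) if no weight equals ±p, and |J_p(ρ)| = n + O(1) if exactly one does. The constants do not depend on n.*

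*Proof.* Represent ξ by f: D → ℝ/ℤ, linear on the boundary. The fiber is {(x,t) : f(x) + nt = 0}, and the monodromy is t ↦ t + 1/n. A circle of weight zero gives a free orbit of capping discs.

Over a circle of weight a ≠ 0 the fiber has a single circle, parametrized by s ↦ (ns, −as). The monodromy rotates it by θ, where nθ ≡ 0 and aθ ≡ −1/n modulo 1. Thus θ = (j − 1/n)/a with jn ≡ 1 mod a, so j/a is in lowest terms. By (2), u_p(θ) is bounded unless |a| = p, in which case |u_p(θ)| = n + O(1). There are no other singular orbits, so (1) finishes the proof. ∎

The next lemma turns reducible models into elements of Ψ(L). A mapping class is *pure* if it preserves each boundary circle.

**Lemma 4.** *Let F be a compact connected oriented surface with nonempty boundary. Let ψ₀ be a pure mapping class with mapping torus M₀, and let c ⊂ F be an essential nonperipheral simple closed curve. Let H ⊂ H¹(M₀;ℝ) consist of the classes that vanish on all images of c under pure mapping classes.*

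*There are an open cone U ⊂ H containing [dt], whose integral classes are fibered, and constants L, K₀ with the following property. Let α₁, α₂, … be distinct primitive integral classes in U whose fibers meet each boundary torus in one circle. Let φ_i⁰ be their capped monodromies. Then for all large i there is φ_i ∈ Ψ(L), on the same closed surface, with*

d(φ_i, φ_i⁰) ≤ K₀ and μ(φ_i) ≤ K₀.

*Proof.* The twists about the images of c generate a normal subgroup G of the pure mapping class group. Two of these curves fill F, so G contains a pseudo-Anosov element. By normality it contains three pairwise independent ones f₁, f₂, f₃.

Consider their attracting and repelling points f_j^± on the boundary of the curve graph, which is hyperbolic [MM]. Choose j ∈ {2,3} with ψ₀(f₁⁺) ≠ f_j⁻. For large m the element f = f₁^m f_j^m is pseudo-Anosov and satisfies ψ₀(f⁺) ≠ f⁻. By the usual ping-pong argument, f^kψ₀ is then pseudo-Anosov for large k. Write f^k as a product of s twists, of either sign, about images c₁, …, c_s of c.

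Place these curves in s different fibers of M₀, in the appropriate order. Cut along an annular neighbourhood of each curve in its fiber, and reglue by the corresponding twist. The result is the mapping torus M of f^kψ₀.

Extend [dt] to a basis of H. Represent the other basis elements by closed forms that vanish near the s annuli. This is possible because their periods there are zero. We obtain closed forms ω_α, linear in α ∈ H, which are constant multiples of dt near the annuli. They therefore define closed forms on M as well.

Choose U so small that, for α ∈ U, these forms are positive on the suspension flows of both M₀ and M. Require also that their classes in M lie over a compact subset of the open fibered face.

For primitive integral α ∈ U, each annulus lies in a fiber of the fibration of M₀ defined by ω_α. So the corresponding fibration of M has the same fiber S°, and its monodromy differs by s Dehn twists. Let φ_i be the capped monodromy in M for α_i. Then d(φ_i, φ_i⁰) ≤ s.

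On each boundary torus the restriction of α_i is primitive, and it tends to infinity if U is small. So each boundary slope occurs for only finitely many i. By (F3), φ_i is pseudo-Anosov for large i. Capping does not increase the stretch factor, since the latter is the growth rate on the fundamental group [FLP, Exposé 10]. Since g ≤ −χ(S°), (F2) gives φ_i ∈ Ψ(L) for a fixed L.

Finally, H₁(S°;ℂ) is the first homology of an infinite cyclic cover of M. As a ℂ[t^{±1}]-module it is a subquotient of a free module, whose rank is the number of 1-cells in a fixed cell structure on M. The homology of the capped fiber is a further quotient. This bounds μ(φ_i). ∎

## 4. Proof of Theorem A

**The examples.** Let F be a sphere with eight holes, and let ξ ∈ H¹(F;ℤ) have weights

7, 37, −13, −31, 43, 97, −61, −79.

Their absolute values form a set 𝒫 of eight distinct primes, all congruent to 1 modulo 6. The first four weights sum to zero, and so do the last four. Let c separate the first four holes from the last four. Then ξ vanishes on every image of c under a pure mapping class.

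Let γ enclose the holes of weights 7 and 37. It cuts F into a pair of pants D₁ and a seven-holed sphere D₂. Let ψ₀ be a Dehn twist about γ. Its mapping torus M₀ consists of D₁ × S¹ and D₂ × S¹, joined by a thickened torus. The two circle factors satisfy [t₁] − [t₂] = ±[γ], and ξ(γ) = ±44.

Choose the handedness of the twist so that ξ extends to integral classes α_n = α₀ + n[dt] with

α_n(t₁) = n + 44,  α_n(t₂) = n.

For large n these lie in the cone U of Lemma 4. Take n ≡ 1 modulo 44∏_{p∈𝒫} p. Then n and n + 44 are coprime to 44 and to every p ∈ 𝒫.

By Lemma 3, the fiber consists of an (n+44)-fold cover of D₁ and an n-fold cover of D₂, joined by an annulus. It is connected and has eight boundary circles. Its Euler characteristic is −(n + 44) − 5n. Its genus therefore satisfies

2g − 2 = 6n + 36.  (6)

Let φ ∈ Ψ(L) be given by Lemma 4. Lemmas 1 and 3 give

|J_p(φ)| = n + O(1) for every p ∈ 𝒫,  and μ(φ) = O(1).

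**The obstruction.** Let ρ ∈ Mod(S_g) have finite order. By Nielsen's theorem, represent it by a diffeomorphism of finite order ν. Put K = d(φ,ρ) + 1 and apply Lemma 2. By Lemma 1(a), κ = O(K) and

n = ν|s_p| + O(K) ≤ νm_p + O(K) for every p ∈ 𝒫.

Let m = min_p m_p, so that n ≤ νm + O(K). Substituting this and (6) into (4) gives

νZ ≤ O(K),  where Z = 2g₀ + e/2 + Σ_p (m_p − m) + 2(m − 1).

Suppose K ≤ εn, where ε > 0 is a sufficiently small constant. Then νm ≥ n/2, so m ≥ 1, and also νZ < n/4.

If Z ≠ 0 then Z ≥ m/2. Indeed, for m = 1 it is a positive multiple of 1/2, and for m ≥ 2 it is at least 2(m − 1). This would give νZ ≥ n/4. Hence Z = 0.

So S_g/ρ is a sphere, and there are exactly eight singular orbits, one in each O_p. Each has 1 or p points, so its size is 1 modulo 6. Now (5) gives

2g − 2 = 6ν − Σ|o| ≡ −8 (mod 6).

This contradicts (6). Therefore K > εn. Since g = 3n + 19, Theorem A follows. ∎

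## 5. Proof of Theorem B

Here we interweave spirals of incommensurable lengths.

**The examples.** Let B be a closed oriented surface of genus h ≥ 1, and put ℓ = 2h + 1. Choose disjoint sections γ₁, …, γ_ℓ of B × S¹ → S¹ whose classes form a basis of H₁(B × S¹;ℤ), with γ₁ = {point} × S¹.

Choose disjoint tubular neighbourhoods V_j of the γ_j, identified with (disc) × S¹ compatibly with the projection to S¹. From each remove (eight open discs) × S¹, leaving D_j × S¹. The resulting manifold M₀ fibers over S¹ with pure monodromy. Use a transverse flow tangent to the circle factor in each V_j.

Let c bound a genus h subsurface of the fiber containing none of the holes. All images of c are null-homologous, so H = H¹(M₀;ℝ) in Lemma 4.

There are arbitrarily many disjoint quadruples of distinct primes with p₁ + p₂ = p₃ + p₄. Indeed, after discarding any finite set of primes, the number of pairs of primes below y exceeds 2y for large y. Two different pairs then have the same sum, and such pairs are disjoint.

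Give the eight holes of each D_j the weights p₁, p₂, −p₃, −p₄ from two such quadruples, using 8ℓ distinct primes in all. Call this set of primes 𝒫, and write j(p) = j if p is used in D_j. The outer circle of D_j has weight zero. So these weights are realized by a closed form β on M₀ with integral periods, pulled back from D_j on each D_j × S¹ and zero elsewhere.

Choose θ₁ = 1, θ₂, …, θ_ℓ close to 1 and linearly independent over ℚ. For large N choose integers

n_j = Nθ_j + O(1),  n_j ≡ 1 modulo ∏_{p∈𝒫} p.

Let ω be the class on B × S¹ with ω(γ_j) = n_j. Represent it by a form close to a multiple of dt and equal to n_j dt on V_j. If the θ_j are close enough to 1, then α = ω + [β] lies in U for large N. It is primitive because it takes two coprime values.

Cut the fiber of α along the tori ∂V_j and cap. Inside V_j we obtain the block of Lemma 3 with n = n_j. Outside we recover the fiber of ω in B × S¹. Its monodromy is a generating deck transformation of an unbranched, possibly disconnected, n₁-fold cyclic cover of B. By (1) it contributes zero to every J_p.

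Lemmas 1, 3 and 4 now give φ ∈ Ψ(L) with

|J_p(φ)| = n_{j(p)} + O(1),  μ(φ) = O(1),  (7)

2g − 2 = (2h − 2)n₁ + 8Σ_j n_j − 8ℓ.  (8)

In particular, g is comparable to N.

**Proof of part 1.** Take h = 1, and choose 1, θ₂, θ₃ to be a basis of a real cubic field. Such a pair (θ₂,θ₃) is badly approximable [Sch, Chapter II, §4]. That is, there is c₀ > 0 with

max_{j=2,3} |k₁θ_j − k_j| ≥ c₀ k₁^{−1/2}  (9)

for all integers k₁ ≥ 1, k₂, k₃.

Let ρ be 1-periodic and put K = d(φ,ρ) + 1. We may assume K ≤ N^{2/5}. By (7) and Lemma 1, ρ_R is not the identity. Apply Lemma 2 to its one nontrivial orbit of components R′. We get κ = O(K) and

n_{j(p)} = ν|s_p| + O(K).  (10)

Since |s_p| ≤ κ, this gives N = O(νK). Thus K/ν = O(K²/N), which tends to zero.

By (8), −χ(R′) ≤ 2g = Σ_p n_{j(p)} + O(1). Combining this with (4) and (10) gives, for large N,

Σ_p (m_p − |s_p|) ≤ 2 + O(K/ν) < 3.

For a suitable sign σ_p we have m_p − |s_p| = Σ_{o∈O_p} (1 − σ_p/b_o). Each term is either zero or at least 1/2. So m_p ≠ |s_p| for at most five primes.

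Each D_j uses eight primes. Hence for each j there is a prime p with j(p) = j and |s_p| = m_p. Call this integer k_j. By (10),

Nθ_j = νk_j + O(K),  1 ≤ k_j = O(K).

Eliminating ν gives |k₁θ_j − k_j| = O(K²/N). By (9), K^{−1/2} = O(K²/N). Thus K is at least a positive constant times N^{2/5}. ∎

**Proof of part 2.** Choose h with ℓ > k. Suppose that along a sequence N → ∞ there are k-periodic maps ρ with d(φ,ρ) bounded.

An orbit of spheres or tori in R contributes O(1) to J_p. Indeed, if it has more than p components then its contribution is zero by (1), and otherwise its homology has dimension at most 2p.

Apply Lemma 2 to the remaining nontrivial orbits of components, of which there are at most k. Their orders ν_i are at most 84g by Hurwitz's bound. Their numbers of singular orbits are bounded, by (7) and Lemma 1. Thus

±n_{j(p)} = Σ_i ν_i s_{p,i} + O(1),

where each s_{p,i} is a sum of boundedly many reciprocals of nonzero integers.

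Pass to a subsequence on which the signs and the numbers of terms are constant, each ν_i/N converges to some x_i, and each denominator is constant or tends to infinity in absolute value. Then every s_{p,i} converges to a rational number. Dividing by N shows that θ₁, …, θ_ℓ lie in the ℚ-span of at most k numbers x_i. This contradicts their linear independence. ∎

## 6. Proof of Theorem C

All constants in this section depend only on L. By enlarging C we may assume that g is large.

**Step 1: a small fiber nearby.** Remove discs around the singularities of φ to obtain S° ⊂ S_g. There are at most 4g − 4 singularities, so N = −χ(S°) lies between 2g − 2 and 6g − 6.

By [FLM, Theorem 1.1], the mapping torus M of φ on S° belongs to a finite list. Let α be its fibered class. By (F2), α/N lies in a fixed compact subset of the union of the open fibered faces. It therefore suffices to treat α/N in a small neighbourhood of one point a₀ of such a face.

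Choose closed forms ω_a, linear in a ∈ H¹(M;ℝ), and a vector field X tangent to ∂M, with ω_{a₀}(X) = 1. Fix a triangulation in general position with respect to ker ω_{a₀}, using Thurston's jiggling lemma [Th4]. Positivity on X and general position persist for nearby classes.

Put r = max(2, b₁(M)) and E = N^{1−1/(2r)}. By Dirichlet's theorem there is an integer 1 ≤ q′ ≤ √N such that q′α/N is within O(E/N) of an integral class. Let u be the primitive class on the ray of that integral class, and put q = ‖u‖. Then

q = O(√N),  α = (N/q)u + O(E/q).  (11)

The form ω_u defines a fibration with a connected fiber F transverse to X, and χ(F) = −q. The restriction of α to F is nonzero. Otherwise α would be a multiple of u, which is impossible because α is primitive and N > q.

**Step 2: the spiral.** Write ω_α = df with f: M → ℝ/ℤ, and identify S° with f^{−1}(0). Rescale X so that df(X) = 1. The time-one map on S° then represents φ.

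By (11), every return time to F is N/q + O(E/q). Choose an integer n₀ smaller than all return times, with n₀q = N + O(E).

Consider the infinite cyclic cover

F̃ = {(y,t) ∈ F × ℝ : f(y) + t = 0 in ℝ/ℤ},

with deck transformation T(y,t) = (y,t+1). The level t = 0 is the juncture F ∩ S°. Flowing y for time t embeds the part 0 < t < n₀ of F̃ in S°. On the part 0 < t < n₀ − 1, this embedding carries T to φ.

**Step 3: a ribbon graph.** The triangulation cuts F into cells, with O(q) edges of bounded length. Since ω_u vanishes along F, (11) shows that the total variation of f on these edges is O(E).

Push the 1-skeleton slightly off ∂F and regard it as a ribbon graph. The *weight* of a boundary cycle is the degree of f on it. While there is a boundary cycle of weight zero and at least one other boundary cycle, delete an edge separating it from another one. This keeps the graph connected and preserves its genus.

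If a single cycle of weight zero remains, then α|_F defines a nonzero class on the capped surface. The loops dual to the edges generate the homology of that surface, so one has nonzero weight. Delete the corresponding edge. It is not a bridge, since its dual loop is nonseparating. The two resulting boundary cycles have nonzero weight.

In either case we obtain a connected ribbon graph Γ ⊂ F all of whose boundary cycles have nonzero weight. If z boundary circles of F have weight zero, then

x := −χ(Γ) = q − z.

The absolute values of the weights sum to O(E).

For n ≤ n₀, let Γ_n be the preimage of Γ in F̃/⟨T^n⟩. A cycle of weight w has gcd(w,n) ≤ |w| lifts. So Γ_n has O(E) boundary cycles, and its total genus is nx/2 + O(E).

Delete the O(E) edges and vertices that meet t = 0, and call the result Δ_n. Each deletion changes the Euler characteristic, the total genus and the number of boundary cycles by at most one. By Step 2, Δ_n embeds in S_g. Taking n = n₀ gives

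n₀x ≤ 2g + O(E).

For the reverse inequality, consider a boundary torus on which ∂F has weight zero. There α = σu, where σ is the average return time to F, so σ ≥ n₀. On this torus S° has σ times as many boundary circles as F. Thus S° has at least n₀z boundary circles, and

2g − 2 ≤ N − n₀z = n₀x + O(E).

Consequently n₀x = 2g + O(E), and 0 < x ≤ q.

**Step 4: closing the spiral.** For a large constant C′, the integers n ≤ n₀ satisfying

2g − C′E ≤ nx ≤ 2g − 2  (12)

form an interval of length at least E/q. This is at least a positive constant times N^{1/4}.

Fix a boundary cycle of Γ, of weight w. If w has v distinct prime factors, inclusion–exclusion shows that every interval of more than 4^v integers contains one coprime to w. Since 0 < |w| = O(N), we have 4^v = N^{o(1)}. So we may choose n satisfying (12) and coprime to w.

Then Γ_n is connected. Capping it gives a closed surface R, of genus at most g by (12). The map T extends to a finite order map of R that rotates the disc over the chosen cycle. Remove a smaller concentric disc and attach a one-holed surface of genus g − genus(R), tapering the rotation to the identity across a collar. This gives a closed surface S′ of genus g with a subsurface rotation ρ′.

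**Step 5: comparison.** The ribbon graph Δ_n lies in both S′ and S_g. Repeatedly delete an edge bordering two different boundary cycles. After O(E) deletions we reach a graph Δ′ each of whose components has one boundary cycle.

The complements of its regular neighbourhoods in S′ and S_g are connected. They have the same Euler characteristic and the same number of boundary circles. So the identification of the two neighbourhoods extends to an orientation-preserving homeomorphism S′ → S_g. Use it to transport ρ′ to a subsurface rotation ρ of S_g.

Let Δ″ consist of the cells of Δ′ that lie in 0 < t < n − 1 and whose images under T also lie in Δ′. It omits only O(E) cells of Γ_n. Near Δ″, both φ and ρ are given by T. Hence η = ρ^{−1}φ is supported on the complement Y of a regular neighbourhood of Δ″.

The surface Y has O(E) boundary circles, and by (12),

χ(Y) = 2 − 2g + nx + O(E) = O(E).

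Thus b₁(Y) = O(E) = O(g^{1−1/(2r)}). Taking the largest r over the finite list of manifolds completes the proof. ∎
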